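\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp exponents for nodal extrema]{Sharp exponents for the nodal extrema of Laplace-Beltrami eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a normalized eigenfunction with eigenvalue $\lambda$ on a closed $n$-dimensional Riemannian manifold reaches the height $a\lambda^{(n-1)/4}$ on at most $C_\eps a^{-2n/(n-1)-\eps}$ of its nodal domains. The exponent $2n/(n-1)$ is optimal. It replaces the exponent $2(n+1)/(n-1)$ obtained by L.~Polterovich and M.~Sodin for surfaces and by G.~Poliquin in general. As an application, we find the optimal growth exponent of the sum of the $p$-th powers of the nodal extrema, for every $p>0$ and in every dimension. The proof uses polynomial approximation and a multilinear restriction estimate with a determinant weight.
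\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Notation}

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge2$, and $\Delta_g\geq 0$ is its Laplace-Beltrami operator. We consider real solutions of
$$\Delta_gu_\lambda=\lambda u_\lambda,\qquad \|u_\lambda\|_2=1,\qquad\lambda\ge1 .$$
The set of nodal domains, that is, of components of $\{u_\lambda\ne0\}$, is denoted by $\mathcal A(u_\lambda)$. We put $m_A=\max_A|u_\lambda|$ and
$$N(u_\lambda,a)=\#\{A\in\mathcal A(u_\lambda):m_A\ge a\lambda^{\frac{n-1}4}\}.$$
Two exponents will appear:
$$p_n=\frac{2n}{n-1},\qquad q_n=\frac{2(n+1)}{n-1}.$$
We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $(M,g)$ and on the fixed exponents $p,\eps,\theta$. Recall that $m_A\lesssim\lambda^{(n-1)/4}$ (see \cite{S}), and that $\#\mathcal A(u_\lambda)\lesssim\lambda^{n/2}$ by the theorems of Courant and Weyl.

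\subsection{Nodal extrema on closed manifolds}

On surfaces, Polterovich and Sodin \cite{PS} proved that $\sum m_A$ and $\sum m_A^2$ are $O(\lambda)$ and that $\sum m_A^6=O(\lambda^{3/2})$. They asked for further restrictions on the sequence $\{m_A\}$. Poliquin \cite{P} showed in all dimensions that $\{x\in A:|u_\lambda|\ge m_A/2\}$ has volume $\gtrsim\lambda^{-n/2}$. Together with Sogge's bounds $\|u_\lambda\|_p\lesssim\lambda^{\delta(p)}$, this gave
\begin{equation}\label{old}
\sum_Am_A^p\lesssim\lambda^{\frac n2+p\delta(p)}\quad(p\ge2),\qquad N(u_\lambda,a)\lesssim a^{-q_n}.
\end{equation}
Here $p\delta(p)=(n-1)(p-2)/8$ for $2\le p\le q_n$.

Nodal domains with large extrema were later counted by means of persistent homology in \cite{PPS,BPPPSS}. Those results cover all linear combinations of eigenfunctions with eigenvalues up to $\lambda$, and they do not improve \eqref{old}. To our knowledge, \eqref{old} has remained the best bound for eigenfunctions. Our main result is the following.

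\begin{theorem}\label{count}
For every $\eps>0$ there is $C=C(M,g,\eps)$ such that
$$N(u_\lambda,a)\le C\,a^{-\frac{2n}{n-1}-\eps}$$
for all eigenfunctions $u_\lambda$ and all $a>0$.
\end{theorem}

On surfaces, the bound $a^{-6}$ of \cite[Corollary 1.7]{PS} thus becomes $a^{-4-\eps}$. For the sums in \eqref{old}, we obtain:

\begin{theorem}\label{sums}
For every $p>0$ and $\eps>0$,
$$\sum_{A\in\mathcal A(u_\lambda)}m_A^p\lesssim
\begin{cases}\lambda^{\frac n2+\eps},&p\le \frac{2n}{n-1},\\[2pt]
\lambda^{\frac{p(n-1)}4},&p>\frac{2n}{n-1}.\end{cases}$$
\end{theorem}

For $p>p_n$, apply Theorem \ref{count} with $\eps<p-p_n$ and sum over dyadic values $a\lesssim1$. For $p\le p_n<q$, H\"older's inequality then gives
$$\sum_A m_A^p\lesssim\big(\lambda^{\frac{q(n-1)}4}\big)^{p/q}\big(\lambda^{\frac n2}\big)^{1-p/q},$$
and the exponent tends to $n/2$ as $q\to p_n$.

Theorem \ref{sums} improves \eqref{old} by a power of $\lambda$ for every $2<p<q_n$. Outside this range \eqref{old} is already sharp. For instance, on surfaces we get $\sum m_A^4\lesssim\lambda^{1+\eps}$ instead of $\lambda^{5/4}$. For $p>p_n$, the whole sum obeys the same bound as its largest term.

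\subsection{Sharpness}

On the flat torus, $\prod\sin(kx_i)$ has $(2k)^n$ nodal domains of equal height, so that $\sum m_A^p\asymp\lambda^{n/2}$. A zonal spherical harmonic has a nodal domain with $m_A\asymp\lambda^{(n-1)/4}$. Hence the exponent $\max\{n/2,\,p(n-1)/4\}$ is optimal for every $p$. The exponent $p_n$ in Theorem \ref{count} is optimal even if $a$ is kept fixed while $\lambda\to\infty$:

\begin{proposition}\label{sphere}
There is $c_n>0$ such that, for every $0<a<c_n$ and every sufficiently large degree, some normalized spherical harmonic of that degree on $\mathbb S^n$ satisfies $N(u_\lambda,a)\ge c_na^{-p_n}$.
\end{proposition}

\begin{remark}
In \cite{P}, highest weight spherical harmonics are proposed as extremals for \eqref{old} when $2<p\leq q_n$. They saturate Sogge's bounds, but they have only $O(\lambda^{1/2})$ nodal domains and fall short of \eqref{old} by a factor $\lambda^{(n-1)/4}$.
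\end{remark}

\begin{remark}
We do not know whether $\eps$ can be removed from Theorem \ref{count}, or from Theorem \ref{sums} when $2<p\le p_n$. Manifolds with boundary are not treated here.
\end{remark}

\subsection{Components of superlevel sets}

Theorem \ref{count} comes from a local estimate. Put $R=\sqrt\lambda$. Fix a Schwartz function $\chi$ with $\chi(0)=1$ and $\widehat\chi$ supported in $(t_0/2,t_0)$, where $t_0=t_0(M,g)$ is small. Let
$$U=R^{-\frac{n-1}2}\chi(\sqrt{\Delta_g}-R),\qquad\text{so that}\qquad Uu_\lambda=\lambda^{-\frac{n-1}4}u_\lambda .$$
The norm $\|f\|$ of the argument of $U$ is that of $L^2(M,g)$. Balls, gradients and norms of $Uf$ refer to the rescaled metric $R^2g$.

\begin{theorem}\label{local}
Let $\eps>0$, let $r\le R^n$ be sufficiently large in terms of $(M,g,\eps)$, and let $a\ge1/r$ and $\|f\|\le1$. If $B_0$ is a ball of radius $r$, then $O(r^\eps a^{-p_n})$ components of $\{x\in2B_0:|Uf(x)|>a/2\}$ contain a point of $B_0$ where $|Uf|\ge a$.
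\end{theorem}

The volume bound of \cite{P} and Sogge's bounds are both sharp, but for $2<p<q_n$ they are not saturated by the same functions. Roughly speaking, a peak of volume $L$ requires $n$ frequencies with determinant at least $1/L$. We control such frequencies by a multilinear estimate, Proposition \ref{multi}. It follows that, off a small set, $Uf$ is close to a polynomial on boxes of volume about $L$. Comparing these approximations for consecutive values of $L$ bounds the number of peaks.

Proposition \ref{multi} is a variant of the theorem of Bennett, Carbery and Tao \cite{BCT}. Their induction on scales loses a power of the determinant at every step, which we cannot afford. Ramos \cite{Ra} removed this loss for the paraboloid in $\R^3$. We avoid it on manifolds of any dimension by polynomial partitioning \cite{GK}, in the spirit of Guth \cite{G}, and we use Zhang's weighted Kakeya inequality \cite{Z} at a single scale. The treatment of curved wave packets follows Guth, Hickman and Iliopoulou \cite{GHI}. Counting components through polynomial approximation is an idea of Yomdin \cite{Y}, of which \cite{BPPPSS} gives a multiscale version. The passage from Theorem \ref{local} to Theorem \ref{count} adapts Tao's argument with sparse balls \cite{T}.

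\subsection{Structure of the paper}

Section \ref{proofs} first derives Theorems \ref{local} and \ref{count} from Proposition \ref{multi}. It then proves that proposition and the partitioning lemma behind it. Section \ref{examples} contains the proof of Proposition \ref{sphere}.

\section{Proofs of main results}\label{proofs}

\subsection{Proof of Theorem \ref{local}}

We use the following standard properties of $U$; see \cite[Section 5.1]{S} and \cite{BGT}. First,
\begin{equation}\label{sogge}
\|Uf\|_\infty+\|\nabla Uf\|_\infty+\|Uf\|_{q_n}\lesssim\|f\|.
\end{equation}
Second, the kernel of $UU^*$ is $O\big((1+Rd_g(x,x'))^{-(n-1)/2}\big)$. Third, up to $O(R^{-\infty})$, the kernel of $U$ is $e^{-iRd_g(x,y)}$ times an amplitude with uniformly bounded derivatives, supported where $d_g(x,y)\asymp t_0$.

Fix a small $\theta>0$ and put
$$\kappa=\lceil r^\theta\rceil,\qquad K=\kappa^{3n+6}.$$
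An error is \emph{negligible} if it is $O_N(r^{-N})$ for all $N$ when the functions involved have norm $O(1)$. Let $m$ be the largest integer such that $\rho_0:=K^{2m}\le\min(r,R)/\kappa$. Then $1\le m\le1/\theta$.

We cover $B_0$ by $O((\kappa K^2)^n)$ cubes $Q\subset2B_0$ of side $\rho_0$, each taken in normal coordinates for $R^2g$ at its center. Write $v=Uf$. Since $\theta$ is arbitrary, it suffices to prove for each $Q$ that
\begin{equation}\label{goal}
\#\{\text{components of }Q\cap\{|v|>\tfrac a2\}\text{ meeting }\{|v|\ge a\}\}\lesssim K^{C(n)}a^{-p_n}.
\end{equation}
We write $g(x)$ for the matrix of the metric in these coordinates. It is close to the identity.

We first express $U$ by oscillatory integrals in $n-1$ variables. Use polar coordinates for $y$ about the center of $Q$, and split the angular variable into small patches parametrized by $\omega\in\R^{n-1}$. Cut the radial variable into about $e^R$ equal intervals, and freeze it in the kernel on each of them. Integrating $f$ over these intervals, we find that near $Q$ and up to a negligible error, $v=Ef_0$ with $\|f_0\|_{L^2(\Omega)}\lesssim1$, where
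$$Ef(x)=J^{-1/2}\int_\Omega e^{i\varphi(x,\omega)}b(x/R,\omega)f(\omega)\,d\omega,\qquad \varphi(x,\omega)=-Rd_g(x/R,y(\omega)).$$
Here $\Omega$ is a disjoint union of $J$ copies of $\R^{n-1}$. On each copy, $b$ has small support and bounded derivatives, and $\partial_x^\alpha\partial_\omega^\beta\varphi=O(R^{1-|\alpha|})$. The covector $\nabla_x\varphi$ has length one for $g(x)$. The map $x\mapsto\partial_\omega\varphi(x,\omega)$ is uniformly a submersion, and its fibers are the geodesics through $y(\omega)$.

By the Cauchy-Schwarz inequality, none of the estimates below depends on $J$. In particular, H\"ormander's $L^2$ theorem \cite[Section 2.1]{S}, applied on hyperplanes transverse to the fibers, gives
\begin{equation}\label{L2}
\int_{B}|Ef|^2\lesssim L\|f\|^2\qquad\text{for every cube $B\subset 3Q$ of side $L$.}
\end{equation}

For $L\in\{K,K^2,\dots,K^m\}$, let $\cB_L$ be the partition of $Q$ into half-open cubes $B$ of side $L$, with centers $x_B$. Let $\psi_B$ be a standard cutoff equal to $1$ on $2B$ and supported in $3B$, and let $F_Bf$ be the Fourier transform of $\psi_BEf$. Since $L^2\le R$, integration by parts shows that $F_Bf$ is negligible in $L^1\cap L^2$ outside the shell
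$$S_B=\{\xi:\big||\xi|_{g(x_B)}-1\big|\le\kappa/L\}.$$
Let $\mu_{B,f}$ be the measure $L^{-1}|F_Bf|^2d\xi$ on $S_B$. Its mass is $O(\|f\|^2)$ by \eqref{L2}. Define
$$G_B(f_1,\dots,f_n)=\Big(\int_{|\det(\xi_1,\dots,\xi_n)|\ge K/L}|\det(\xi_1,\dots,\xi_n)|\prod_{i=1}^nd\mu_{B,f_i}(\xi_i)\Big)^{\frac1{n-1}}.$$
The next estimate is proved in Section \ref{Smulti}.

\begin{proposition}\label{multi}
For all $f_1,\dots,f_n\in L^2(\Omega)$,
$$\sum_{B\in\cB_L}G_B(f_1,\dots,f_n)\lesssim\kappa^{n+1}\prod_{i=1}^n\|f_i\|^{\frac2{n-1}}.$$
\end{proposition}

Put $\alpha=ca$, where the small constant $c$ will be chosen at the end. A \emph{box} is a rectangular box centered at the origin, with arbitrary orientation.

\begin{lemma}\label{structure}
For each $B\in\cB_L$ there are functions $b_B,h_B$ on $\R^n$ and a box $\cK_B$, with sides $O(1)$ and volume $O(K/L)$, such that $|v-b_B-h_B|\le\alpha$ on $2B$ and
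$$\operatorname{supp}\widehat{b_B}\subset\cK_B,\qquad\|\widehat{b_B}\|_1\lesssim r,\qquad\sum_{B\in\cB_L}\|h_B\|_2^2\lesssim KL\alpha^{2-p_n}.$$
If $L=K$, one can take $h_B=0$.
\end{lemma}

\begin{proof}
The Fourier transforms of $b_B$ and $h_B$ will be restrictions of $F_Bf_0$ to subsets of $S_B$, so the bound on $\|\widehat{b_B}\|_1$ follows from \eqref{L2}. If $L=K$, assign all of $S_B$ to $b_B$. Otherwise, let $\mu=\mu_{B,f_0}$, with mass $|\mu|$, and put
$$G_B=G_B(f_0,\dots,f_0),\qquad \tau=C\kappa\alpha^{2-p_n}(G_B+r^{-n}),$$
with $C$ large. By Proposition \ref{multi}, it is enough to assign to $h_B$ a set of $\mu$-measure at most $\tau$. If $|\mu|\le\tau$, we assign all of $S_B$ to it.

Suppose that $|\mu|>\tau$. Take any $\xi_1\in S_B$. Given $\xi_1,\dots,\xi_{k-1}$ with span $V$, let $d_k>0$ be the least number such that
$$\mu\{\xi:\dist(\xi,V)>d_k\}=\tau/n,$$
and take any $\xi_k\in S_B$ in this set. The $n$-tuples so obtained have $\mu^{\otimes n}$-measure $|\mu|(\tau/n)^{n-1}$. To each of them attach the box $\cK$ with half-sides $2,d_2,\dots,d_n$ along the Gram-Schmidt basis of $\xi_1,\dots,\xi_n$. Then
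$$\mu(S_B\setminus\cK)\le\tau,\qquad|\cK|\le2^{n+2}|\det(\xi_1,\dots,\xi_n)|.$$
Let $t$ be the infimum of the volumes of these boxes. If $t<2^{n+2}K/L$, choose one of volume $O(K/L)$ as $\cK_B$. Assign $S_B\cap\cK_B$ to $b_B$ and the rest of $S_B$ to $h_B$.

Otherwise all our tuples are counted in $G_B$, so $G_B^{n-1}\gtrsim t|\mu|\tau^{n-1}$. Choose a box with $|\cK|\le2t$. As $\cK$ is star-shaped, polar coordinates give $|\cK\cap S_B|\lesssim\kappa t/L$. Since $(p_n-2)(n-1)=2$, we obtain
$$\Big(\int_{\cK\cap S_B}|F_Bf_0|\Big)^2\lesssim\kappa t|\mu|\lesssim\kappa\,(G_B/\tau)^{n-1}\le\alpha^2/C.$$
So the frequencies in $\cK\cap S_B$ contribute at most $\alpha/2$ pointwise. We take $b_B=0$ and assign $S_B\setminus\cK$ to $h_B$.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Let $B^+$ be the cube of $\cB_{KL}$ that contains $B\in\cB_L$. If $L=K^m$, we put instead $B^+=Q$, $b_Q=0$ and $h_Q=v\mathbf 1_{2Q\cap\{|v|>\alpha\}}$. Since $p_n=(2+q_n)/2$, the bounds \eqref{sogge} and \eqref{L2} give $\int_{2Q}|v|^{p_n}\lesssim\rho_0^{1/2}=K^m$. Hence $\|h_Q\|_2^2\lesssim K^m\alpha^{2-p_n}$. At every scale we therefore have
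\begin{equation}\label{hsum}
\sum_{B\in\cB_L}\|h_{B^+}-h_B\|^2_{L^2(2B)}\lesssim K^2L\alpha^{2-p_n}.
\end{equation}

\emph{Step 1: a chain of approximations.} When working on $B\in\cB_L$, widen $\cK_B$ and $\cK_{B^+}$ so that all their sides are at least $\kappa^2/L$. Both then have volume $O(K/L)$. Let $P_B$ be the Fourier multiplier given by a standard bump equal to $1$ on $\cK_B$ and supported in $2\cK_B$.

We define functions $v_0=0,v_1,\dots,v_{2m}$ on $Q$ by running through the scales from $K^m$ down to $K$. At each scale, on each cube $B$, we make the two successive replacements
$$b_{B^+}\longrightarrow P_Bb_{B^+}\longrightarrow b_B .$$
At the end, $|v-v_{2m}|\le\alpha$. With $\beta_B=b_B-b_{B^+}$, the two increments are $(1-P_B)\beta_B$ and $P_B\beta_B$. In each replacement, the increment $w$ and the new function have Fourier support in \emph{the same} box $\cK$. This box is $\cK_{B^+}$ for the first replacement and $2\cK_B$ for the second.

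Tile $\R^n$ by translates $Y$ of the box $Y_0$ dual to $\cK$. Note that $|Y_0|\gtrsim L/K$ and $\operatorname{diam}(\kappa Y_0)\lesssim L/\kappa$. We have $\beta_B=h_{B^+}-h_B+O(\alpha)$ on $2B$, and $\beta_B=O(r)$ everywhere. The kernel of $P_B$ is bounded in $L^1$, and negligible in $L^1$ outside a ball of radius $O(L/\kappa)$. Hence $w=h'+O(\alpha)$ on $\frac32B$, where $\|h'\|_2\lesssim\|h_{B^+}-h_B\|_{L^2(2B)}$. Convolving $w$ with a reproducing kernel adapted to $Y_0$, we get
$$|w(x)|\le\tfrac12C_1\alpha+C|Y_0|^{-1/2}\|h'\|_{L^2(x+\kappa Y_0)},\qquad x\in B,$$
where $C_1$ does not depend on $c$.

Call $Y\cap B$ \emph{active} for this replacement if $|w|\ge C_1\alpha$ somewhere on it. There are $O(\kappa^n\|h'\|_2^2\,\alpha^{-2}|Y_0|^{-1})$ active sets in $B$. By \eqref{hsum}, the total number of active sets, over all replacements, is $O(K^4\alpha^{-p_n})$.

The new function is Fourier supported in $\cK$, and its Fourier transform has $L^1$ norm $O(r)$. On $Y$ it therefore differs from its Taylor polynomial $P$ of degree $\kappa$ by at most $rC^\kappa/\kappa!\le\alpha$. By the Milnor-Thom bound (see \cite{M}), each set $Y\cap B\cap\{|P|>t\}$ has $O(\kappa^{C(n)})$ components.

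\emph{Step 2: counting.} Put $s=a/(4m+4)$ and $t_l=a-ls$ for $1\le l\le2m+1$, so that $t_l>a/2$. Choose $c$ such that $(2mC_1+2)\alpha<s/2$.

In each component counted in \eqref{goal}, pick a point $x$ with $|v(x)|\ge a$. Let $A_l$ be the component of $Q\cap\{|v|>t_l\}$ containing $x$. Let $i(l)$ be the largest $i$ such that $|v_i-v_{i-1}|\ge C_1\alpha$ somewhere on $A_l$. It exists because $|v_{2m}(x)|>2mC_1\alpha$. The sequence $i(l)$ is nondecreasing with values in $\{1,\dots,2m\}$, so $i(l)=i(l+1)=:i$ for some $l\le 2m$.

Take $y\in A_l$ with $|v_i(y)-v_{i-1}(y)|\ge C_1\alpha$. It lies in a set $Y\cap B$ that is active for the $i$-th replacement. Let $P$ be the corresponding polynomial. All later increments are smaller than $C_1\alpha$ on $A_{l+1}$, so
$$|v-P|\le(2mC_1+2)\alpha<s/2\qquad\text{on }A_{l+1}\cap Y\cap B.$$
In particular, $y$ belongs to a component $W$ of $Y\cap B\cap\{|P|>t_l-s/2\}$. The set $W\cap A_{l+1}$ is nonempty and open in $W$. It is also closed in $W$, because the last inequality gives $|v|>t_{l+1}$ at its limit points in $W$. Hence $W\subset A_{l+1}$.

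Thus $W$ determines the component we started with. By Step 1, there are $O(K^{C(n)}a^{-p_n})$ possibilities for $W$.
\end{proof}

\subsection{Proof of Theorem \ref{count}}

Write $u=u_\lambda$ and $N=N(u,a)$. Let $X$ contain one maximum point of $|u|$ from each of the $N$ nodal domains. By \eqref{sogge}, these points are centers of disjoint balls of radius $\asymp a$ on which $|Uu|\ge a/2$. As $q_n\le6$, this gives $N\lesssim a^{-n-6}$. We may therefore suppose that $a$ is small. By Courant's bound $N\lesssim R^n$, we may also suppose that $a\ge R^{-(n-1)/2}$.

Fix a large integer $k$. Put $r_0=2/a$ and $r_{j+1}=r_j^{6n+20}$, and let $N_j(x)=\#(X\cap B(x,r_j))$. Each $x\in X$ satisfies $N_{j+1}(x)\le N^{1/k}N_j(x)$ for some $j<k$. Fix a value of $j$ that works for at least $N/k$ points, and choose among them a maximal $r_{j+1}$-separated set $\{z_i\}$. Then
\begin{equation}\label{sparse}
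N/k\le\sum_iN_{j+1}(z_i)\le N^{1/k}\sum_iN_j(z_i).
\end{equation}

Let $B_i=B(z_i,r_j)$, and let $U_i:L^2(M,g)\to L^2(3B_i)$ be $U$ followed by restriction. Put $\tau=a^{(n+3)/2}$, and let $\Pi_i$ be the spectral projection of $U_i^*U_i$ onto $[\tau^2,\infty)$. We can write $\Pi_i=V_iU_i$ with $\|V_i\|\le1/\tau$. For $i\ne l$, the bound on the kernel of $UU^*$ gives
$$\|\Pi_i\Pi_l\|\le\tau^{-2}\|U_iU_l^*\|\le C\tau^{-2}r_j^nr_{j+1}^{-1/2}\le1/N.$$
Hence $\big(\sum\|\Pi_iu\|^2\big)^2\le\|\sum\Pi_iu\|^2\le2\sum\|\Pi_iu\|^2$, that is, $\sum\|\Pi_iu\|^2\le2$.

We also have $\|U_i(u-\Pi_iu)\|\le\tau$. With the gradient bound in \eqref{sogge}, this yields $|U(u-\Pi_iu)|\le C\tau^{2/(n+2)}\le a/8$ on $2B_i$. Thus $|U\Pi_iu|\ge7a/8$ on $X\cap B_i$, while $|U\Pi_iu|\le a/8$ on the nodal set of $u$ in $2B_i$.

Apply Theorem \ref{local} to $\Pi_iu/\|\Pi_iu\|$, with level $7a/(8\|\Pi_iu\|)$, radius $\min(r_j,R^n)$ and exponent $\eps'$. Note that a ball of radius $R^n$ is all of $M$. We get
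$$N_j(z_i)\lesssim r_j^{\eps'}a^{-p_n}\|\Pi_iu\|^{p_n}.$$
Since $p_n\ge2$, \eqref{sparse} gives $N^{1-1/k}\lesssim a^{-p_n-\eps'(6n+20)^k}$. It remains to take $k$ large and then $\eps'$ small. \qed

\subsection{Proof of Proposition \ref{multi}}\label{Smulti}

Let $d=\lceil1/\theta\rceil$. A \emph{curve} is a polynomial map $\gamma$ of degree at most $d$ from a compact interval to $\R^n$, with $1/2\le|\gamma'|\le2$. We need three tools. The first is the usual wave packet decomposition; compare \cite[Section 5]{GHI}.

\begin{lemma}\label{packets}
Let $Q'$ be a cube of side $\rho\in[L^2,\rho_0]$ that meets $Q$. Every $f\in L^2(\Omega)$ is a sum of packets $f_T$ such that, for every subfamily $\mathbb T$ and $f_{\mathbb T}=\sum_{T\in\mathbb T}f_T$,
$$\|f_{\mathbb T}\|^2\lesssim\sum_{T\in\mathbb T}\|f_T\|^2\lesssim\|f\|^2.$$
Finitely many packets carry a curve $\gamma_T$, defined for $|t|\le C\rho$, with $|\gamma_T''|\lesssim1/\rho$. Say that such a packet \emph{passes} $x$ at time $t$ if $|\gamma_T(t)-x|\le C_0\kappa\rho^{1/2}$. If $x_B\in Q'$, then $F_Bf_{\mathbb T}$ is negligible in $L^2$ outside the $O(\kappa/L)$-neighborhood of
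$$\{g(x_B)\gamma_T'(t):T\in\mathbb T\text{ passes $x_B$ at time }t\}.$$
\end{lemma}

\begin{proof}
Let $z$ be the center of $Q'$. Cut $fe^{i\varphi(z,\cdot)}$ by a smooth partition of unity at scale $\rho^{-1/2}$. Expand each piece in a Fourier series on a slightly larger cube, and multiply the terms by a cutoff and by $e^{-i\varphi(z,\cdot)}$. This gives packets with centers $\omega_T$ and frequencies $v_T$. The norm bounds follow from Parseval's identity.

On $2Q'$, all $\omega$-derivatives of $\varphi(x,\omega)-\varphi(z,\omega)$ are $O(\rho)$. Integration by parts in $\omega$ shows that $Ef_T(x)$ decays rapidly in
$$\rho^{-1/2}|\partial_\omega\varphi(x,\omega_T)-\partial_\omega\varphi(z,\omega_T)-v_T|.$$
Suppose this quantity is at most $\kappa$ at some $x_T\in2Q'$. Then all such points lie within $O(\kappa\rho^{1/2})$ of the unit speed geodesic through $x_T$ directed towards $y(\omega_T)$. Let $\gamma_T$ be its Taylor polynomial of degree $d$. Since $(\rho/R)^d\le\kappa^{-d}\le1/r$, the error is $O(1)$ in position and $O(1/r)$ in velocity. Packets that do not pass $x_B$ are therefore negligible on $3B$.

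If $T$ passes $x_B$ at time $t$, then $\nabla_x\varphi(x,\omega)=g(x_B)\gamma_T'(t)+O(\kappa/L)$ for $x\in3B$ and $\omega\in\operatorname{supp}f_T$. Integration by parts in $x$ gives the frequency localization. Each error carries a factor $J^{-1/2}\|f_T\|$ and decays rapidly for $|v_T|\gg\rho$, so the errors can be summed by the Cauchy-Schwarz inequality.
\end{proof}

The second tool is Zhang's multilinear Kakeya theorem for varieties \cite[Section 6]{Z}; see also \cite[Section 1.5]{ZK}. For finite families $\Gamma_1,\dots,\Gamma_n$ of curves, weights $w_\gamma\ge0$ and $W>0$, it gives
\begin{multline}\label{zhang}
\int_{\R^n}\Big(\sum_{\gamma_i\in\Gamma_i}\frac{w_{\gamma_1}\cdots w_{\gamma_n}}{W^n}\int_{\{|\gamma_i(t_i)-x|\le W\ \forall i\}}|\det(\gamma_i'(t_i))|\,dt\Big)^{\frac1{n-1}}dx\\
\lesssim W^n\prod_{i=1}^n\Big(\sum_{\gamma\in\Gamma_i}w_\gamma\Big)^{\frac1{n-1}}.
\end{multline}
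The case $w_\gamma=1$, $W=1$ is the cited theorem, since a union of $N$ curves lies in a one-dimensional variety of degree at most $dN$. The general case follows by scaling and by replacing each curve with a suitable number of small translates.

The third tool is proved in Section \ref{Spart}. In its statement, a curve \emph{passes} $x$ at time $t$ if $|\gamma(t)-x|\le\eta$.

\begin{lemma}\label{partition}
Given $\Lambda_0$, there is $D_*=D_*(n,\theta,\Lambda_0)$ such that the following holds for large $r$. Let $1/r\le\eta\le\kappa^{-3}$, and let $\nu$ be a measure on a finite subset $X$ of a unit cube. Then there are numbers $\Lambda\ge\Lambda_0$ and $D\in[\Lambda^{6/\theta},D_*]$, a set $X'\subset X$ with $\nu(X')\ge\nu(X)/\Lambda$, and successively finer partitions $\cO_0,\dots,\cO_{k_*}$ of $X'$ into cells, where $0\le k_*\le n$. Moreover, each curve can be declared \emph{marked} at certain cells, so that:
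\begin{enumerate}[\rm(i)]
\item Each cell of $\cO_k$ lies in a cube of side $1/D$ and has measure at most $\Lambda D^{-k}\nu(X)$.
\item Each curve passes points of at most $\Lambda D$ cells of $\cO_k$, and is marked at no more than $\Lambda$ cells of $\cO_k$. A curve marked at a cell is marked at its parent.
\item Let $\gamma_1,\dots,\gamma_n$ pass $x\in X'$ at times $t_1,\dots,t_n$. Suppose that, for every $k\le k_*$, fewer than $n-k$ of them are marked at the cell of $\cO_k$ containing $x$. Then $|\det(\gamma_i'(t_i))|\le\kappa^{3n+4}\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{multi}]
We show by induction on $\rho\in[1,\rho_0]$ that, for a suitable constant $C_*$ and every cube $Q'$ of side $\rho$,
\begin{equation}\label{induction}
\sum_{B\in\cB_L,\ x_B\in Q'}G_B(f_1,\dots,f_n)\le C_*\kappa^n\rho^\theta\prod_i\|f_i\|^{\frac2{n-1}}.
\end{equation}
This suffices because $\rho_0^\theta\le\kappa$. Normalize $\|f_i\|=1$.

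\emph{The case $\rho\le L^2$.} Enlarge $Q'$ to side $L^2$ and apply Lemma \ref{packets}. Let $\sigma$ be a frequency cube of side $\kappa/L$. By \eqref{L2}, up to a negligible error,
$$\mu_{B,f_i}(\sigma)\lesssim\sum_T\|f_{i,T}\|^2,$$
where $T$ runs over the packets that pass $x_B$ with $g(x_B)\gamma_T'(t)$ within $O(\kappa/L)$ of $\sigma$. Each $T$ occurs for $O(1)$ cubes $\sigma$ of a grid.

Take $W=C\kappa L$ with $C$ large. Within distance $2W$ of $x_B$, the velocity $\gamma_T'$ varies by $O(\kappa/L)$. The determinants counted in $G_B$ are at least $K/L$, so they are comparable to the determinants of the corresponding velocities. Hence, for every $x\in B$, the quantity $G_B$ is bounded by a constant times the integrand of \eqref{zhang} with weights $\|f_{i,T}\|^2$, plus a negligible error. We conclude that $\sum G_B\lesssim(W/L)^n\lesssim\kappa^n$.

\emph{The case $\rho>L^2$.} The cubes with $G_B\le r^{-n}$ contribute at most $1$. Let $X$ be the set of centers of the other cubes, put $\nu(\{x_B\})=G_B(f_1,\dots,f_n)$, and let $S=\nu(X)$. Apply Lemma \ref{packets} to each $f_i$. After dividing lengths and times by $\rho$, apply Lemma \ref{partition} with
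$$\eta=C_0\kappa\rho^{-1/2}\le C_0\kappa/L.$$
The two meanings of passing then agree.

Fix $x_B\in X'$. The \emph{level} of a packet is the largest $k$ such that its curve is marked at the cell of $\cO_k$ containing $x_B$, or $-1$ if there is none. Discard the packets that do not pass $x_B$, and split each $f_i$ according to level. This splits $F_Bf_1\otimes\dots\otimes F_Bf_n$ into $O(1)$ tensors, indexed by tuples $(j_1,\dots,j_n)$ of levels. Note that $G_B^{(n-1)/2}$ is a weighted $L^2$ norm of this tensor, and so obeys the triangle inequality.

Call a tuple \emph{$k$-good} if at least $n-k$ of its entries are $\ge k$. If it is not $k$-good for any $0\le k\le k_*$, then (iii) and Lemma \ref{packets} show that its tensor is negligible outside the region $|\det(\xi_i)|\lesssim\kappa^{3n+5}/L$. This region is not counted in $G_B$.

Group the other tuples according to the least $k$ for which they are $k$-good. Whether this least value equals $k$ depends only on the truncated levels $\min(j_i,k)$. Moreover, the truncated level of a packet is the same at all points of a cell $O\in\cO_k$. Let $f_{i,O,j}$ be the sum of the packets of $f_i$ that pass some point of $O$ and have truncated level $j$. We have shown that
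\begin{equation}\label{dominant}
G_B(f_1,\dots,f_n)\lesssim G_B(f_{1,O,j_1},\dots,f_{n,O,j_n})
\end{equation}
for some $k$ and some tuple $(j_i)$ with at least $n-k$ entries equal to $k$, where $O$ is the cell of $\cO_k$ containing $x_B$. The negligible errors have been absorbed using $G_B>r^{-n}$.

The same $k$ and $(j_i)$ work on a set $X''\subset X'$ with $\nu(X'')\gtrsim S/\Lambda$. By (ii), the sum $\sum_O\|f_{i,O,j_i}\|^2$ is $O(\Lambda D)$ in general, and $O(\Lambda)$ if $j_i=k$. Hence
$$\prod_{i=1}^n\sum_O\|f_{i,O,j_i}\|^2\lesssim\Lambda^nD^k.$$
Put $S_O=\nu(X''\cap O)$ and $I=C_*\kappa^n(\rho/D)^\theta$. By (i), \eqref{dominant} and the induction hypothesis,
$$S_O\le\Lambda D^{-k}S,\qquad S_O\lesssim I\prod_i\|f_{i,O,j_i}\|^{\frac2{n-1}}.$$
Write $S_O=S_O^{1/n}S_O^{(n-1)/n}$ and use H\"older's inequality:
$$S/\Lambda\lesssim\sum_OS_O\lesssim(\Lambda D^{-k}S)^{\frac1n}\,I^{\frac{n-1}n}\,(\Lambda^nD^k)^{\frac1n}.$$
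The factors $D^{\pm k}$ cancel, and we get
$$S\le C\Lambda^5I\le C\Lambda^{-1}C_*\kappa^n\rho^\theta,$$
with $C$ independent of $\Lambda_0$ and $C_*$. Taking $\Lambda_0\ge\max(2,2C)$ and $C_*\ge2$ proves \eqref{induction}.
\end{proof}

\subsection{Proof of Lemma \ref{partition}}\label{Spart}

We use the polynomial partitioning theorem \cite[Theorem 4.1]{GK} for weighted points. It says that for a finitely supported measure on $\R^k$ and $D\ge1$, there is a nonzero polynomial of degree at most $D$ such that each component of the complement of its zero set carries a fraction $O(D^{-k})$ of the mass. The difficulty is that most of $X$ may lie very close to the zero set. When this happens, we record the polynomial and try again.

For a nonzero polynomial $P$, define
$$P^\sharp(x)=\sum_\beta\eta^{|\beta|}|\partial^\beta P(x)|,\qquad\zeta_P(x)=\nabla P(x)/P^\sharp(x),$$
so that $|\zeta_P|\le1/\eta$. We begin with two observations, in which the constants depend only on $n$, $d$ and $\deg P$.

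\smallskip
(a) \emph{Let $\tau\ge C\eta$. If $|\zeta_{P'}(x)|\le1/\tau$ for every nonzero $P'=\partial^\beta P$, $|\beta|\geq 0$, then $P$ has no zero in $B(x,\tau/C)$.}

Indeed, the numbers $M_j=\max_{|\beta|=j}|\partial^\beta P(x)|$ satisfy $M_{j+1}\le C'\tau^{-1}\sum_{i\ge0}\eta^iM_{j+i}$. Downward induction on $j$ gives $M_{j+1}\le2C'M_j/\tau$. In particular $M_0\ne0$, and Taylor's formula proves the claim.

\smallskip
(b) \emph{For each curve $\gamma$ there is a set $\Sigma$ of at most $C$ times such that $|\gamma'(t)\cdot\zeta_P(x)|\le C/\dist(t,\Sigma)$ whenever $\gamma$ passes $x$ at time $t$.}

Indeed, fix a finite set $Z$ in the unit ball on which no nonzero polynomial of degree at most $\deg P$ vanishes identically. Let $p_z(t)=P(\gamma(t)+\eta z)$ for $z\in Z$. Let $\Sigma$ consist of the points of the parameter interval nearest to the complex roots of those $p_z$ that are not identically zero. Equivalence of norms, applied to the polynomial $z\mapsto\gamma'(t)\cdot\nabla P(\gamma(t)+\eta z)$, gives
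$$|\gamma'(t)\cdot\nabla P(x)|\le C\max_Z|p_z'(t)|\le\frac{C\max_Z|p_z(t)|}{\dist(t,\Sigma)}\le\frac{CP^\sharp(x)}{\dist(t,\Sigma)}.$$

\smallskip
\emph{The iteration.} At round $s\ge0$ we have a set $X_s\subset X$ and a finite family $\cP_s$ of polynomials. The ratio $\nu(X)/\nu(X_s)$, and the number and degrees of the polynomials, are bounded by a constant $C_s$ that depends only on $s,n,\theta,\Lambda_0$. Moreover, the matrix
$$H(x)=\mathrm{Id}+\sum_{P\in\cP_s}\zeta_P(x)\zeta_P(x)^{\mathsf T}$$
satisfies $\det H\ge\kappa^{2s}$ on $X_s$. We start with $X_0=X$ and $\cP_0=\varnothing$.

Take $r$ so large that $\kappa$ dominates all constants arising in the rounds $s\le n/\theta+2$. In those rounds $\det H\le\kappa r^{2n}$, which forces $s<n/\theta+1$. So it is enough to show that each round either proves the lemma or produces the next round.

For $x\in X_s$, consider the norm $|\zeta|_*=(\zeta\cdot H(x)^{-1}\zeta)^{1/2}$. Order the coordinate vectors greedily, so that $e_k$ has the largest distance in this norm from the span of $e_1,\dots,e_{k-1}$. Call this distance $h_k=h_k(x)$, and put $h_0=1$. Then
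\begin{equation}\label{greedy}
\begin{gathered}
1\ge h_1\ge\dots\ge h_n,\qquad h_1\cdots h_n=(\det H)^{-1/2},\\
|\zeta|_*\gtrsim h_k|\zeta|\quad\text{for }\zeta\in\operatorname{span}(e_1,\dots,e_k).
\end{gathered}
\end{equation}
For the last bound, note that the matrix of $e_1,\dots,e_k$ in their Gram-Schmidt basis is $\operatorname{diag}(h_1,\dots,h_k)$ times a unipotent triangular matrix with entries bounded by $1$.

Let $k_*$ be the largest $k\geq 0$ with $h_k\ge\kappa^3\eta$. After discarding all but a fixed fraction of the mass of $X_s$, we may assume that the order of the coordinates and $k_*$ do not depend on $x$.

Choose $\Lambda\ge\Lambda_0$ large in terms of $C_s$, and put $D=\lceil\Lambda^{6/\theta}\rceil$. Let $P_0$ be a product of $O(D)$ affine functions that cuts a neighborhood of the unit cube into a grid of side $1/D$. By averaging over translations, we arrange that half of the remaining mass is at distance at least $1/(4nD)$ from the grid, and we discard the rest. For $1\le k\le k_*$, let $P_k(x_1,\dots,x_k)$ be a partitioning polynomial of degree at most $D$ for the projection of $\nu$ to the first $k$ coordinates.

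Call a remaining point $x$ \emph{bad} if $|\zeta_P(x)|_*\ge\kappa$ for some nonzero $P=\partial^\beta P_k$ with $1\le k\le k_*$ and $|\beta|\ge0$. Suppose that the bad points carry at least half of the remaining mass. Then we take them as $X_{s+1}$, and add all these polynomials to $\cP_s$. Since
$$\det(H+\zeta\zeta^{\mathsf T})=(1+|\zeta|_*^2)\det H,$$
this produces the next round.

\smallskip
\emph{The last round.} Otherwise, let $X'$ be the set of remaining points that are not bad. The cells $O\in\cO_k$ are the nonempty intersections of $X'$ with the components $\widetilde O$ of $\{P_0P_1\cdots P_k\ne0\}$. The bound $\nu(X')\ge\nu(X)/\Lambda$ and property (i) hold by construction.

For $x\in X'$ and $k\ge1$, \eqref{greedy} gives $|\zeta_P(x)|\lesssim\kappa/h_k$ for all nonzero $P=\partial^\beta P_k$. By (a), the monotonicity of $h_k$ and the choice of the grid,
\begin{equation}\label{ball}
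B(x,h_k(x)/\kappa^2)\subset\widetilde O\qquad\text{for }x\in O\in\cO_k,\quad0\le k\le k_*.
\end{equation}
This radius is at least $\kappa\eta$, so a curve that passes $x$ enters $\widetilde O$. A curve $\gamma$ enters $O(dD)$ components, because $(P_0\cdots P_k)\circ\gamma$ has degree $O(dD)$.

Let $\Sigma_\gamma$ be the union of the sets given by (b) for $P\in\cP_s$. Declare $\gamma$ marked at $O$ if $\gamma(\Sigma_\gamma)$ meets $\widetilde O$. The size of $\Sigma_\gamma$ is bounded in terms of $C_s$, independently of $D$. This proves (ii).

Finally, let $\gamma_i,t_i,x$ be as in (iii). The hypothesis forces $k_*<n$. Put
$$\ell_i=\max\big(\eta,\min(1,\dist(t_i,\Sigma_{\gamma_i}))\big),$$
and reorder the curves so that $\ell_1\ge\dots\ge\ell_n$. For $k\le k_*$, at least $k+1$ of them are not marked at the cell of $\cO_k$ containing $x$. By \eqref{ball} and $|\gamma_i'|\le2$, this gives
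$$\ell_{k+1}\ge h_k/\kappa^3.$$
The same bound holds for $k_*<k<n$, since then $h_k<\kappa^3\eta$.

By (b) and $|\zeta_P|\le1/\eta$, we have $|H(x)^{1/2}\gamma_i'(t_i)|\le C/\ell_i$, where $C$ is bounded in terms of $C_s$. Hadamard's inequality and \eqref{greedy} now give
$$|\det(\gamma_i'(t_i))|\le C^n\,\frac{h_1\cdots h_n}{\ell_1\cdots\ell_n}\le C^n\kappa^{3n}h_n\le\kappa^{3n+4}\eta.$$
This is (iii). \qed

\section{Proof of Proposition \ref{sphere}}\label{examples}

We repeat periodically a radial barrier of the kind used by Nazarov and Sodin \cite{NS}. The average of $e^{iy\cdot\omega}$ over $\omega\in\mathbb S^{n-1}$ equals $1$ at $y=0$ and is negative on some sphere $|y|=s_0$. Rational points are dense in $\mathbb S^{n-1}$, so the same is true for the average with respect to some even probability measure on finitely many rational points. The latter average is periodic in $y$.

Given a large $\rho$, spread each atom of this measure uniformly over a cap of radius $c/\rho$, with $c$ small. We obtain an even density $F$ with $\|F\|_2\lesssim\rho^{(n-1)/2}$. Put $w(y)=\int e^{iy\cdot\omega}F(\omega)\,d\omega$. Then $\{|y|\le\rho\}$ contains $\gtrsim\rho^n$ disjoint balls such that $w>1/2$ at their centers and $w<0$ on their boundaries.

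For $x=(x',x_{n+1})\in\mathbb S^n$, define
$$u_k(x)=\int_{\mathbb S^{n-1}}(x_{n+1}+ix'\cdot\omega)^kF(\omega)\,d\omega.$$
This is a real spherical harmonic of degree $k$. In the coordinates $y=kx'$ near the north pole, $u_k\to w$ locally uniformly. For large $k$, it therefore has $\gtrsim\rho^n$ nodal domains on which it exceeds $1/2$.

The vectors $(i\omega,1)$ are isotropic, so Wick's formula gives
$$\|u_k\|_2^2=I_k\iint\Big(\frac{1+\omega\cdot\omega'}2\Big)^kF(\omega)F(\omega')\,d\omega\,d\omega',$$
where $I_k=\int_{\mathbb S^n}(x_1^2+x_{n+1}^2)^k\lesssim k^{-(n-1)/2}$. By Schur's test, the double integral is $O(k^{-(n-1)/2}\|F\|_2^2)$. Hence $\|u_k\|_2\lesssim(\rho/k)^{(n-1)/2}$.

After normalization, we have $\gtrsim\rho^n$ nodal domains with $m_A\gtrsim\rho^{-(n-1)/2}\lambda^{(n-1)/4}$. Taking $\rho$ to be a small multiple of $a^{-2/(n-1)}$ completes the proof. \qed

\end{document}
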